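\documentclass[leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\wykl}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\graph}{\operatorname{graph}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Dimension-free {\L}ojasiewicz inequalities]{Dimension-free {\L}ojasiewicz inequalities\\ and the Ackermann hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the {\L}ojasiewicz inequality for real polynomial mappings of degree $d$ holds in $L^p$, for every finite $p$, with an exponent independent of the number of variables and of the number of equations. We obtain such inequalities also for the separation of semialgebraic sets, for semialgebraic mappings and for the gradient. For polynomial mappings we determine the growth of the best exponent: as a function of $p$, it lies exactly at the level $\lfloor\log_2(d/3)\rfloor+2$ of the Ackermann hierarchy. It follows that the real log canonical threshold of a polynomial of given degree tends to infinity with the codimension $n$ of its real zero set, but in the worst case only at an inverse Ackermann rate. For sextics the least threshold is of order $\log^* n$.
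\end{abstract}

\subjclass[2020]{14P10, 14P05, 14B05, 42B20.}
\keywords{{\L}ojasiewicz exponent, semialgebraic set, polynomial mapping, real log canonical threshold, Ackermann function.}

\maketitle

\section*{Introduction}

The {\L}ojasiewicz inequality says that a point at which a system of equations is almost satisfied is close to a true solution. Its exponent governs error bounds, rates of convergence and volumes of sublevel sets, and much work has gone into estimating it by the degree $d$ and the number of variables $N$. The complex case was settled by J.~Koll\'ar \cite{K1} and by S.~Ji, J.~Koll\'ar, B.~Shiffman \cite{JKS}. In the real case, after the general bounds of P.~Solern\'o \cite{So}, J.~Gwo\'zdziewicz \cite{G} showed that a polynomial $f$ of degree $d$ with a strict local minimum $f(0)=0$ satisfies
\begin{equation}\tag{G}
f(x)\ge C|x|^{(d-1)^N+1}
\end{equation}
near the origin, and J.~Koll\'ar \cite{K2} treated systems of inequalities with an isolated solution. Without any assumption on the zero set, K.~Kurdyka and S.~Spodzieja \cite{KS} proved that a polynomial mapping $F:\rr^N\to\rr^m$ of degree $d$ satisfies
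\begin{equation}\label{KS}\tag{KS}
|F(x)|\ge C\dist(x,F^{-1}(0))^{d(6d-3)^{N-1}}
\end{equation}
on every ball. K.~Kurdyka, S.~Spodzieja and A.~Szlachci\'nska \cite{KSS} passed to closed semialgebraic sets $X,Y\subset\rr^N$. They obtained the local inequality
\begin{equation}\label{KSS}\tag{KSS}
\dist(x,X)+\dist(x,Y)\ge C\dist(x,X\cap Y)^{d(6d-3)^{N+r-1}},
\end{equation}
where $r$ counts the inequalities describing $X$ and $Y$. S.~Basu and A.~Mohammad-Nezhad \cite{BM} later gave bounds which do not involve $r$. For a polynomial $f$ of degree $d\ge2$ with $f(0)=0$, D.~D'Acunto and K.~Kurdyka \cite{DK} proved that near the origin
\begin{equation}\label{DK}\tag{DK}
|\nabla f(x)|\ge C|f(x)|^{1-1/L},\qquad L=d(3d-3)^{N-1}.
\end{equation}

All these exponents grow exponentially with $N$. This cannot be avoided, as the classical mapping $(x_1^d,x_1-x_2^d,\ldots,x_{N-1}-x_N^d)$ shows (see \cite{K2}). In this example, however, the approximate solutions fill only a very thin neighbourhood of a curve. One may therefore ask whether the dimension still matters when the quotient
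$$
\dist(x,F^{-1}(0))^\eta/|F(x)|
$$
is required to be $p$-integrable rather than bounded.

In this article we show that it does not. For all $d$ and $p$, a single exponent $\eta$ works for all real polynomial mappings of degree $d$, in any number of variables and with any number of components (see Theorem \ref{main} in Section \ref{secLp}). We also remove $N$ from \eqref{KSS} and \eqref{DK} in this sense (see Corollaries \ref{sep}, \ref{maps} and Theorem \ref{grad}). The best exponent grows very fast. It is bounded by an elementary function of $p$ for $d=2$, it is a tower of height proportional to $p$ for $d=3$, and it climbs one level of the Ackermann hierarchy each time the degree is doubled. In particular it has no primitive recursive bound in $d$ and $p$. As an application we estimate, from both sides, the least possible real log canonical threshold in terms of the degree and the codimension of the real zero set (see Theorem \ref{volume} in Section \ref{secvol}).

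The upper bounds rest on a regularization of polynomials by their rank. This method goes back to W.~Schmidt \cite{Sch}. It was developed by B.~Green and T.~Tao \cite{GT}, by T.~Ananyan and M.~Hochster \cite{AH} and, for Gaussian anticoncentration, by D.~Kane \cite{Ka}. Its usual form costs one Ackermann level for each unit of the degree, while a relative version has polynomial bounds \cite{LZ}. We use a version in which the decomposition depends on auxiliary variables, and which costs one level for each doubling of the degree. The examples of Section \ref{secex}, obtained by nesting the classical one, show that this cost is inherent in the {\L}ojasiewicz inequality itself.

\section{The {\L}ojasiewicz exponent in $L^p$}\label{secLp}

Throughout, $|\cdot|$ is the Euclidean norm and $\vol$ is the Lebesgue measure. The distance to the empty set is $1$, and a quotient is taken to be $0$ where its denominator vanishes. Let $F:\rr^N\to\rr^m$ be a polynomial mapping and let $g_1,\ldots,g_r$ be polynomials on $\rr^N$, all of degree at most $d$. Put
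$$
\Phi(x)=|F(x)|+\sum_{j=1}^r\max\{0,-g_j(x)\},\qquad X=\Phi^{-1}(0).
$$
Thus $X=\{F=0,\ g_1\ge0,\ldots,g_r\ge0\}$, and we call $\Phi$ the \emph{residual} of this description. For a positive integer $p$, or $p=\infty$, let
$$
\wykl_p(\Phi)=\inf\{\eta>0:\ \dist(\cdot,X)^\eta/\Phi\in L^p_{\rm loc}(\rr^N)\}.
$$
Then $\wykl_\infty(\Phi)$ is the usual {\L}ojasiewicz exponent. Since $\Phi$ is locally Lipschitz, one easily checks that $(1-N/p)\wykl_\infty(\Phi)\le\wykl_p(\Phi)\le\wykl_\infty(\Phi)$, so $\wykl_p(\Phi)$ tends to the usual exponent as $p\to\infty$. Denote by
$$
\wykl(d,r,p)
$$
the supremum of $\wykl_p(\Phi)$ over all $N$, all $m$ and all $F,g_1,\ldots,g_r$ as above.

The \emph{Ackermann functions} are defined by
$$
A_1(m)=2^m,\qquad A_{k+1}(0)=1,\qquad A_{k+1}(m+1)=A_k(A_{k+1}(m)).
$$
So $A_2(m)$ is a tower of $m$ twos. Writing $A^{\circ l}$ for the $l$-th iterate of $A$, we have
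\begin{equation}\label{ack}
2m\le A_k(m)\le A_{k+1}(m),\qquad A_k^{\circ l}(m)\le A_k^{\circ l}(A_{k+1}(m))=A_{k+1}(m+l).
\end{equation}
For $d\ge2$ let $k(d)$ be the least $k\ge1$ such that $d<3\cdot2^{k-1}$, that is,
$$
k(d)=\lfloor\log_2(d/3)\rfloor+2 .
$$

\begin{theorem}\label{main}
Let $d\ge2$ and $k=k(d)$. There is an integer $c$, depending only on $d$, such that for all $p\ge10$ and $r\ge0$,
\begin{equation}\label{eqmain}
\tfrac12A_k(\lfloor p/10\rfloor)\le\wykl(d,r,p)\le A_k^{\circ c}(p+r).
\end{equation}
If, additionally, $d\in\{3,6,12,24,\ldots\}$, then
\begin{equation}\label{eqmain2}
\wykl(d,r,p)\le A_k(c(p+r)).
\end{equation}
\end{theorem}

The theorem is proved in Section \ref{secproofs}. If $\eta$ is the right-hand side of \eqref{eqmain} or of \eqref{eqmain2}, the proof gives, for every ball $B$,
\begin{equation}\label{measure}
\vol\{x\in B:\ \Phi(x)\le\eps,\ \dist(x,X)>\eps^{1/\eta}\}=O(\eps^{p+1})\quad\hbox{as }\eps\to0.
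\end{equation}
In words, all $\eps$-approximate solutions, except for a set of volume $O(\eps^{p+1})$, are $\eps^{1/\eta}$-close to true solutions. Only the exponents are independent of the dimension; the implied constant depends on $\Phi$ and $B$.

The number of inequalities, unlike that of equations, has to appear. Consider the system $x_1^2=0$, $x_{i+1}^2\le x_i$ for $i=1,\ldots,r$, whose only solution is $0$. On the box $\frac14\eps^{2^{-i}}\le x_i\le\frac12\eps^{2^{-i}}$, $i=1,\ldots,r+1$, we have $\Phi\le\eps$, and the volume of the box is at least a constant times $\eps$. Hence $\wykl(2,r,2)\ge2^r$.

Following \cite{KSS}, we describe a closed semialgebraic set $X$ by two numbers $r(X)$ and $\kappa(X)$. They are such that $X$ is a finite union of basic closed sets, each given by equations and at most $r(X)$ inequalities, of degrees at most $\kappa(X)$.

\begin{cor}\label{sep}
Let $X,Y\subset\rr^N$ be closed semialgebraic sets, let $r=r(X)+r(Y)$ and $d=\max\{2,\kappa(X),\kappa(Y)\}$. Then for $\eta>\wykl(d,r,p)$,
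$$
\frac{\dist(x,X\cap Y)^\eta}{\dist(x,X)+\dist(x,Y)}\in L^p_{\rm loc}(\rr^N).
$$
\end{cor}

Indeed, we may assume that $X,Y\neq\emptyset$. Let $X_i$, $Y_j$ be their basic pieces and $\Phi_{ij}$ the residual of $X_i\cap Y_j$. Let $x$ range over a ball. If $X_i$ and $Y_j$ are pieces nearest to $x$, then $\Phi_{ij}(x)\le C(\dist(x,X)+\dist(x,Y))$ and $\dist(x,X\cap Y)\le C\dist(x,X_i\cap Y_j)$. So the quotient is at most a constant times $\sum_{i,j}\dist(x,X_i\cap Y_j)^\eta/\Phi_{ij}(x)$.

\begin{cor}\label{maps}
Let $F:X\to\rr^m$ be a continuous semialgebraic mapping on a closed set $X\subset\rr^N$, let $r=r(\graph F)$ and $d=\max\{2,\kappa(\graph F)\}$. Then for $\eta>\wykl(d,r,p)$ the function $\dist(x,F^{-1}(0))^\eta/|F(x)|$ is $p$-integrable on bounded subsets of $X$.
\end{cor}

Indeed, if $(x,F(x))$ lies in a basic piece of the graph with residual $\Phi_i$, then $\Phi_i(x,0)\le C|F(x)|$. The function $\Phi_i(\cdot,0)$ is the residual of a subset of $F^{-1}(0)$, and we conclude as above.

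\medskip
The gradient inequality has a dimension-free form as well. Here we prove the existence of the exponent but do not determine its growth.

\begin{theorem}\label{grad}
For all positive integers $d,p$ there is $\eta\ge1$ with the following property. For every $N$ and every polynomial $f$ on $\rr^N$ of degree at most $d$ with $f(0)=0$, the function $|f|^{1-1/\eta}/|\nabla f|$ is $p$-integrable near the origin.
\end{theorem}

\section{The volume of sublevel sets}\label{secvol}

Let $f\ne0$ be a real polynomial with $f(0)=0$. Its \emph{real log canonical threshold} $\lambda_0(f)$ is the supremum of all $\lambda$ such that $|f|^{-\lambda}$ is integrable near the origin. Equivalently, it is the supremum of all $\lambda$ such that $\vol\{x\in B:|f(x)|\le\eps\}=O(\eps^\lambda)$ for a small ball $B$ centred at the origin. One always has $\lambda_0(f)\ge1/\deg f$ (see \cite{CW}, \cite{LP}). Estimates of these volumes based on effective {\L}ojasiewicz inequalities were given in \cite{DHPA}.

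Denote by $\Lambda(D,n)$ the infimum of $\lambda_0(f)$ over all such polynomials of degree at most $D$, in any number of variables, whose real zero set has codimension at least $n$ at the origin. One might expect $\Lambda(D,n)$ to be of order $n/D$. This is the threshold of a positive definite form of degree $D$ on $\rr^n$. Moreover, by a theorem of T.~de Fernex, L.~Ein and M.~Musta\c t\u a \cite{dFEM}, an ideal generated by forms of degree $D$ with complex zero set of codimension $n$ has log canonical threshold at least $n/D$. The real situation is very different. Put
$$
\alpha_k(n)=\min\{m\ge1:A_k(m)\ge n\},
$$
so that $\alpha_1(n)=\lceil\log_2n\rceil$ and $\alpha_2(n)=\log^*n$ for $n\ge2$.

\begin{theorem}\label{volume}
Let $D\ge4$ and $k=k(\lfloor D/2\rfloor)$. There is an integer $c$, depending only on $D$, such that for all $n\ge1$,
$$
\alpha_k^{\circ c}(n)-1\le\Lambda(D,n)\le2\alpha_k(n)+1 .
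$$
In particular $\Lambda(D,n)\to\infty$ as $n\to\infty$. The upper bound is realized by sums of squares with a single real zero. If, additionally, $D\in\{6,12,24,\ldots\}$, then $\Lambda(D,n)\ge\alpha_k(n)/c$. Thus $\Lambda(6,n)$ is of order $\log^*n$.
\end{theorem}

Let $\beta_0(f)$ be the supremum of all $\beta$ such that $\int e^{itf}\varphi\,dx=O(t^{-\beta})$ as $t\to\infty$, for all smooth $\varphi$ supported in a sufficiently small neighbourhood of the origin. For forms, B.~J.~Birch \cite{Bi} proved a rate of decay linear in the codimension of the complex critical set. For polynomials and their real critical sets we have

\begin{cor}\label{osc}
Let $f$ be a polynomial of degree at most $D$, $D\ge4$, with a critical point at the origin. If its real critical set has codimension at least $n$ there, then
$$
\beta_0(f)\ge\tfrac23\Lambda(2D-2,n),
$$
and this bound tends to infinity with $n$. On the other hand, there is such a polynomial, with an isolated real critical point, for which $\beta_0(f)\le2\alpha_k(n)+2$, where $k=k(\lfloor D/2\rfloor)$.
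\end{cor}

Indeed, split the integral by a cutoff $\chi(\nabla f/\delta)$ with $\delta=t^{-1/3}$. The part where $|\nabla f|\le2\delta$ is $O(\delta^{2\lambda})$ for all $\lambda<\lambda_0(|\nabla f|^2)$. In the other part each integration by parts gains the factor $t^{-1}\delta^{-2}=t^{-1/3}$. This gives the first assertion. For the second, take the nonnegative polynomial from Theorem \ref{volume}. Its isolated zero is an isolated critical point. If $\beta_0(f)>q$ for an integer $q\ge1$, then the image of $\varphi\,dx$ under $f$ has a density of class $C^{q-1}$ which vanishes on the negative half-line. So $\lambda_0(f)\ge q$. Hence $\beta_0(f)\le\lambda_0(f)+1$.

\section{Polynomials in few quadrics}\label{secquad}

The point of the next lemma is that $L$ is polynomial in $\nu$. The proof combines the curves of least gradient used in \cite{DK} with the treatment of few quadrics by Lagrange multipliers due to A.~Barvinok \cite{Ba} and D.~Grigoriev, D.~Pasechnik \cite{GP}.

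\begin{lemma}\label{quadrics}
Let $q_1,\ldots,q_l$ be polynomials of degree at most $2$ on $\rr^\nu$, let $Q$ be a real polynomial of degree at most $l$, and assume that $f=Q(q_1,\ldots,q_l)$ is nonnegative. Put $L=(4l(\nu+2))^{l^2+l+1}$. Then on every ball we have $\dist(u,f^{-1}(0))\le Cf(u)^{1/L}$ for some constant $C$.
\end{lemma}

{\bf Proof.} It suffices to prove, for every $R>0$, that
\begin{equation}\label{gradq}
|\nabla f(u)|\ge C^{-1}f(u)^{1-1/L}\quad\hbox{if }|u|\le R\hbox{ and }f(u)>0\hbox{ is small}.
\end{equation}
Indeed, a trajectory of $-\nabla f$ starting at a point $u$ with $|u|\le R/2$ and $f(u)$ small then has length $O(f(u)^{1/L})$ and ends at a zero of $f$.

Write $w=(u,v)\in\rr^{\nu+1}$ and $Y_t=\{w:f(u)=t,\ |w|=R\}$. We may assume that $Y_t\ne\emptyset$ for all small $t>0$. Let $\kk$ be an algebraic closure of $\rr(t,s)$, and put
$$
\Psi(w)=(f(u)-t)^2+(|w|^2-R^2)^2+s|\nabla f(u)|^2 .
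$$
Then $\Psi=\hat Q(\hat q_1,\ldots,\hat q_{l'})$, where $l'=l^2+l+1$, $\deg\hat Q\le2l$, and the $\hat q_a$ are the polynomials $q_i$, $\langle\nabla q_i,\nabla q_j\rangle$ and $|w|^2$, all of degree at most $2$. Since $\rr^{\nu+1}$ is Zariski dense in $\kk^{\nu+1}$, there is $b\in\rr^{\nu+1}$ such that $s^2b$ is a regular value of $\nabla\Psi$ over $\kk$. The equation $\nabla\Psi=s^2b$ then has finitely many solutions. They correspond to the solutions $(w,z)$ of
$$
z_a=\hat q_a(w),\quad a=1,\ldots,l',\qquad \sum_a\partial_a\hat Q(z)\nabla\hat q_a(w)=s^2b .
$$
These equations have bidegrees at most $(2,1)$ and $(1,2l)$ respectively. By the bihomogeneous B\'ezout theorem, the number of solutions is at most the coefficient of $\alpha^{\nu+1}\beta^{l'}$ in $(2\alpha+\beta)^{l'}(\alpha+2l\beta)^{\nu+1}$, which does not exceed $(4l)^{l'}\binom{\nu+1+l'}{l'}\le L$.

By the Nullstellensatz, there are nonzero polynomials $\Pi_i(t,s,T)$ of degree at most $L$ in $T$ such that $\Pi_i(t,s,w_i)=0$ for all real $t,s,w$ with $s\ne0$ and $\nabla\Psi(w)=s^2b$. We may assume that $s$ does not divide $\Pi_i$.

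Fix a small $t>0$. As $s\to0^+$, the minimum points of the coercive function $\Psi-s^2\langle b,w\rangle$ remain bounded, and their limit points minimize $|\nabla f|$ on $Y_t$. So some minimum point $w$ of $|\nabla f|$ on $Y_t$ satisfies $\Pi_i(t,0,w_i)=0$ for all $i$. Choose such a point $w(t)=(u(t),v(t))$ semialgebraically. Each coordinate of $u(t)$ is a bounded Puiseux series of degree at most $L$ over $\rr(t)$, so its exponents have a common denominator at most $L$. Therefore $|u'(t)|=O(t^{1/L-1})$. Differentiating $f(u(t))=t$, we get $1\le|\nabla f(u(t))|\,|u'(t)|$, and \eqref{gradq} follows.\hfill$\square$

\section{Polynomials with small gradient}\label{secsmall}

In this section and the next we fix an integer $D\ge3$. A function is called \emph{elementary} if it is bounded by $A_1^{\circ c}$ for some $c$ depending only on $D$. The letter $C$ and the constants in $O(\cdot)$ may depend on the given polynomials and balls, but not on $\eps$. All assertions involving $\eps$ are made for sufficiently small $\eps>0$. We fix Euclidean norms on all finite-dimensional spaces of polynomials that occur.

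The \emph{rank} $\rk h$ of a real form $h$ of degree $j\ge2$ is the codimension of $\{\nabla h=0\}$ in $\cc^N$. For $j=2$ it is the usual rank. We use Schmidt's theorem \cite{Sch} in the form given by D.~Kazhdan, A.~Lampert and A.~Polishchuk \cite{KLP}: $h$ is a sum of at most $(j-1)\rk h$ products of two complex forms of positive degrees. Taking real parts, we obtain

\begin{lemma}\label{schmidt}
If $h$ is a real form of degree $j\ge2$ and $\rk h<\rho$, then $h=\sum_l a_lb_l$, where there are at most $2j\rho$ terms, $a_l,b_l$ are real forms and $1\le\deg a_l\le j/2$.
\end{lemma}

Let $G_1,\ldots,G_\rho$ be forms of degree $e$ in $\rho$ variables. Consider the matrix of the mapping $(B_l)\mapsto\sum B_lG_l$ from $\rho$-tuples of forms of degree $\rho e-e$ to forms of degree $\rho e$. By a \emph{Macaulay minor} we mean a minor of this matrix whose order is the dimension of the target; this order is at most $2^{\rho(e+1)}$. By Macaulay's theorem, some such minor is nonzero if and only if the $G_l$ have no common zero in $\cc^\rho\setminus\{0\}$.

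\begin{lemma}\label{sublevel}
Let $G:\rr^\rho\to\rr^\rho$ be a polynomial mapping of degree at most $e$, $e\ge1$, with coefficients bounded by $R$. Assume that some Macaulay minor of its part of degree $e$ has modulus at least $\theta\in(0,1]$. Put $a=2^{e+3}$. Then for $0<\delta\le R$,
$$
\vol\{u:|u|\le R,\ |G(u)|\le\delta\}\le C\theta^{-\rho}\delta^{\rho/a},
$$
where $C$ depends only on $e,\rho,R$.
\end{lemma}

{\bf Proof.} By Cramer's rule, every monomial of degree $t\ge\rho e$ can be written as $B_0+\sum B_lG_l$, where the polynomials $B_0,\ldots,B_\rho$ have degrees less than $t$ and coefficients $O(1/\theta)$. By induction, every monomial of degree at most $t$ is a linear combination of the products $u^\beta G^\gamma$, $|\beta|<\rho e$, $|\gamma|\le t$, with coefficients $O(\theta^{-t})$.

Fix such expansions for the $a^\rho$ monomials of degree less than $a$ in each variable. The number of pairs $(\beta,\gamma)$ with $|\beta|<\rho e$ and $|\gamma|<\rho$ equals
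$$
\binom{\rho e+\rho-1}{\rho}\binom{2\rho-1}{\rho}<a^\rho .
$$
So some combination $\Pi$ of these monomials, with largest coefficient of modulus $1$, has only terms with $|\gamma|\ge\rho$ in its expansion. On the set in question we have $|\Pi|\le C\theta^{-a\rho}\delta^\rho$.

If $\pi$ is a polynomial in one variable of degree less than $a$ and $\pi_i$ is any nonzero coefficient of it, then $\int_{-R}^R|\pi|^{-1/a}\le C|\pi_i|^{-1/a}$ by the Remez inequality. Applying this in each variable in turn, we get $\int_{[-R,R]^\rho}|\Pi|^{-1/a}\le C$. Chebyshev's inequality ends the proof.\hfill$\square$

\medskip
The following lemma is the main tool. Put $c_0=2\cdot4^{D+1}$.

\begin{lemma}\label{key}
There is an elementary function $E_0(\rho)\ge\rho$ with the following property. Let $2\le j\le D$, let $W$ be a linear space of polynomials of degree at most $j$ on $\rr^N$, and let $p,q,\rho$ be positive integers with
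$$
\rho\ge c_0q(p+\dim W).
$$
Let $V$ be the space of the parts of degree $j$ of the elements of $W$, and $V^0$ the span of the forms in $V$ of rank less than $\rho$. Then for every $R$, the following holds for all $x$ with $|x|\le R$ outside a set of volume $O(\eps^p)$. If $H\in W$ has part $h$ of degree $j$ and
$$
\|H\|\le1/\eps,\qquad\|h\|\le R,\qquad|\nabla H(x)|\le\eps^{1/q},
$$
then $\dist(h,V^0)\le\eps^{1/E_0(\rho)}$.
\end{lemma}

{\bf Proof.} We may assume that $V^0\neq V$. Put $e=j-1$, $a=2^{e+3}$ and $\delta=\eps^{1/q}$. For $h\in V$ and $U=(U_1,\ldots,U_e)\in(\rr^N)^e$ let
$$
T_h(U)=\partial_{U_1}\cdots\partial_{U_e}\nabla h\in\rr^N .
$$
For linear mappings $\iota:\rr^\rho\to(\rr^N)^e$ and $\pi:\rr^N\to\rr^\rho$, the Macaulay minors of $\pi\circ T_h\circ\iota$ are polynomials in $h\in V$ of degree at most $2^{\rho D}$. Choose finitely many of them, $\Delta_1,\ldots,\Delta_t$, spanning the same space as all of them.

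If $\rk h\ge\rho$, then some $\Delta_i(h)$ is nonzero. Indeed, the complexification of a generic real subspace of dimension $\rho$ meets the cone $\{\nabla h=0\}$ only at the origin, and on it $\rho$ generic real combinations of the derivatives of $h$ have no other common zero. Since $T_h(w,\ldots,w)=e!\,\nabla h(w)$, it remains to take $\iota$ diagonal.

So the common real zeros of the $\Delta_i$ lie in $V^0$. Since $\dim V\le\rho$ and $q\le\rho$, the inequality \eqref{KS} for $(\Delta_1,\ldots,\Delta_t)$ gives an elementary function $E_0$ such that
\begin{equation}\label{minor}
\max_i|\Delta_i(h)|\ge\delta^{1/(2a)}\quad\hbox{if }\|h\|\le R\hbox{ and }\dist(h,V^0)>\eps^{1/E_0(\rho)} .
\end{equation}

Let $\mathcal H$ be the set of $H\in W$ with $\|H\|\le1/\eps$ whose part $h$ of degree $j$ satisfies the two conditions in \eqref{minor}. Fix $H\in\mathcal H$, and let $\iota,\pi$ correspond to a largest $|\Delta_i(h)|$. Then $\iota$ is injective. On each translate of its image, the part of degree $e$ of $\pi\circ T_h$ is $\pi\circ T_h\circ\iota$. So Lemma \ref{sublevel} and Fubini's theorem give, for any fixed $C'$,
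\begin{equation}\label{multi}
\vol\{U:|U|\le C',\ |T_h(U)|\le C'\delta\}=O(\delta^{\rho/(2a)}),
\end{equation}
uniformly in $H$.

We now use Weyl differencing, as in \cite{Bi}. Let $S=\{x:|x|\le R,\ |\nabla H(x)|\le C\delta\}$. By the Cauchy--Schwarz inequality applied $e$ times, the set of $(x,U)$ such that $x+\sum\omega_iU_i\in S$ for all $\omega\in\{0,1\}^e$ has volume at least a constant times $(\vol S)^{2^e}$. For such $(x,U)$, the alternating sum of the values of $\nabla H$ at these points equals $T_h(U)$, so $T_h(U)=O(\delta)$. By \eqref{multi}, $\vol S=O(\delta^{2\rho/c_0})$.

Finally, $\mathcal H$ contains an $\eps$-net with $O(\eps^{-2\dim W})$ elements. If $|\nabla H(x)|\le\delta$ for some $H\in\mathcal H$, then $|\nabla H'(x)|\le C\delta$ for some $H'$ in the net. So all such points $x$ form a set of volume $O(\eps^{2\rho/(c_0q)-2\dim W})=O(\eps^p)$.\hfill$\square$

\section{Reduction of degrees}\label{secred}

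By a \emph{system} we mean a tuple $P=(P_1,\ldots,P_m)$ of real polynomials in $(x,y)\in\rr^N\times\rr^s$ with $\deg_xP_i\le D$. We say that $P$ has \emph{size at most} $\sigma$, where $\sigma\ge2$, if $m$, $s$ and all $\deg_yP_i$ are at most $\sigma$. The number $N$ is not restricted. A number $\eta\ge1$ is called \emph{$p$-admissible} for $P$ if for every $R$ the set
$$
\{x:\ \exists_y\ \ |(x,y)|\le R,\ \ |P(x,y)|\le\eps,\ \ \dist((x,y),P^{-1}(0))>\eps^{1/\eta}\}
$$
has volume $O(\eps^p)$. This property is preserved if we increase $\eta$ or decrease $p$.

Let $j\ge3$. A system $P'$, in the same variables $x$ and possibly more variables $y$, is a \emph{reduction of $P$ at the degree $j$} if it arises from $P$ as follows. One component of $x$-degree $j$ is replaced by a component of smaller $x$-degree, and some components of $x$-degree at most $j/2$ are added.

We will use Newton's method in the following standard form. Suppose that a mapping $\Theta$ has uniformly bounded second derivatives on the unit ball around $x$, and that $d\Theta(x)$ has a right inverse of norm at most $M$, where $M\ge1$. If $M^2|\Theta(x)|$ is small enough, then $\Theta$ has a zero within $2M|\Theta(x)|$ of $x$.

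\begin{proposition}\label{step}
There is an increasing elementary function $E(\sigma)\ge\sigma^2$ with the following property. Every system $P$ of size at most $\sigma$ has a finite, possibly empty, family of reductions of size at most $E(\sigma)$ such that if $\eta\ge1$ is $E(\sigma)$-admissible for all of them, then $E(\sigma)\eta$ is $\sigma$-admissible for $P$.
\end{proposition}

{\bf Proof.} Let $P^-$ consist of the components of $x$-degree at most $2$, let $P^{(j)}$ consist of those of $x$-degree $j$, and let $P^+=(P^{(3)},\ldots,P^{(D)})$. Write $P_i=\sum_\beta y^\beta P_{i\beta}(x)$. The number of the coefficients $P_{i\beta}$ is at most $\tau=\sigma(\sigma+1)^\sigma$. We consider points $(x,y)$ of a fixed ball with $|P(x,y)|\le\eps$, and we call a set of points $x$ \emph{negligible} if its volume is $O(\eps^\sigma)$.

\medskip
\emph{Step 1. The equations of $x$-degree at most $2$.} Let $U_1$ and $U_2$ be the spans of the linear and of the quadratic parts of the coefficients of $P^-$. Put $l=2\tau+\sigma$ and
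$$
L(\nu)=(4l(\nu+l+2))^{l^2+l+1},\qquad\rho(\nu)=8c_0L(\nu)(\sigma+\nu+\tau).
$$
We construct a space $U\supset U_1$ of linear forms, of dimension $\nu$, and a space $U_2'\subset U_2$ whose elements are polynomials in the forms from $U$. Start with $U=U_1$ and $U_2'=0$. As long as some form in $U_2\setminus U_2'$ has rank less than $\rho(\nu)$, adjoin it to $U_2'$, and adjoin to $U$ the fewer than $\rho(\nu)$ linear forms on which it depends. This happens at most $\tau$ times. Each time $\nu+2$ is at most raised to a power elementary in $\sigma$. So the final values of $\nu$ and $L=L(\nu)$ are elementary in $\sigma$.

Let $G$ be the mapping whose components are a basis of $U$, followed by a basis of a complement of $U_2'$ in $U_2$. Then
$$
P^-(x,y)=K(G(x),y)
$$
for a polynomial mapping $K(z,y)$. Moreover, $|K|^2$ is a polynomial of degree at most $2\sigma+2\le l$ in at most $l$ polynomials of degree at most $2$. These are the coordinates $y$, the coordinates $z$ corresponding to the complement, and bases of $U_1$ and $U_2'$ written in the first $\nu$ coordinates $z$. By Lemma \ref{quadrics}, there is a point $(z',y')$ such that
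\begin{equation}\label{core}
K(z',y')=0,\qquad|(z',y')-(G(x),y)|=O(\eps^{1/L}).
\end{equation}

\emph{Claim.} Outside a negligible set we have
\begin{equation}\label{regular}
|\lambda\cdot dG(x)|\ge\eps^{1/(8L)}|\lambda|\quad\hbox{for all vectors }\lambda .
\end{equation}
Indeed, apply Lemma \ref{key} with $j=2$, $p=\sigma$, $q=8L$, $\rho=\rho(\nu)$ to the span of the components of $G$. By construction $V^0=0$. So, outside a negligible set, if \eqref{regular} fails for a unit vector $\lambda$, then the quadratic part of $\lambda\cdot G$ tends to zero with $\eps$. Its linear part is then bounded away from zero, and hence so is its gradient at $x$. This contradiction proves the Claim.

\medskip
\emph{Step 2. The nondegenerate case.} Suppose that
\begin{equation}\label{nondeg}
|\lambda'\cdot dG(x)+\lambda\cdot d_xP^+(x,y)|\ge\eps^{1/(4L)}|(\lambda',\lambda)|\quad\hbox{for all }\lambda',\lambda .
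\end{equation}
By \eqref{core}, the mapping $\Theta(x')=(G(x')-z',P^+(x',y'))$ satisfies $\Theta(x)=O(\eps^{1/L})$, and $d\Theta(x)$ has a right inverse of norm $O(\eps^{-1/(4L)})$. So $\Theta$ has a zero $x'$ with $|x'-x|=O(\eps^{3/(4L)})$. Then $P(x',y')=0$, and
\begin{equation}\label{case1}
\dist((x,y),P^{-1}(0))\le\eps^{1/(2L)} .
\end{equation}

\medskip
\emph{Step 3. The degenerate case.} Suppose that \eqref{regular} holds and that \eqref{nondeg} fails for a unit vector $(\lambda',\lambda)$. Then $|\lambda|\ge C^{-1}\eps^{1/(8L)}$. Dividing by $|\lambda|$, we may assume that
\begin{equation}\label{degenerate}
|\lambda|=1,\quad|\lambda'|=O(\eps^{-1/(8L)}),\quad|\lambda'\cdot dG(x)+\lambda\cdot d_xP^+(x,y)|\le\eps^{1/(9L)} .
\end{equation}
Write $\lambda=(\lambda_3,\ldots,\lambda_D)$ according to the decomposition of $P^+$. Let $W_j$ be the span of the components of $G$ and of the coefficients of $P^{(3)},\ldots,P^{(j)}$. Put $q_D=9L$ and, for $j=D,\ldots,3$,
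$$
\rho_j=c_0q_j(\sigma+\nu+2\tau),\qquad b_j=E_0(\rho_j),\qquad q_{j-1}=3b_j .
$$
These numbers are elementary in $\sigma$. Let $V_j$ and $V_j^0$ be the spaces of Lemma \ref{key} for $W_j$ and $\rho_j$.

Let $j$ be the largest index such that $|\lambda_j|\ge\eps^{1/(2b_j)}$. It exists because $|\lambda|=1$. The polynomial
$$
H=\lambda'\cdot G+\sum_{i=3}^j\lambda_i\cdot P^{(i)}(\cdot,y)
$$
belongs to $W_j$ and has norm at most $1/\eps$. Since $2b_i<q_j$ for $i>j$, we get $|\nabla H(x)|\le\eps^{1/q_j}$ from \eqref{degenerate}. The part of degree $j$ of $H$ is that of $\lambda_j\cdot P^{(j)}(\cdot,y)$, and it is bounded. By Lemma \ref{key}, outside a negligible set this part lies within $\eps^{1/b_j}$ of $V_j^0$.

Divide $\lambda_j$ by a coordinate of largest modulus, say the one with index $i_0$. We obtain a vector $\mu$ with $\mu_{i_0}=1$ and $|\mu_i|\le1$. Write
$$
\mu\cdot P^{(j)}(\cdot,y)=h(y,\mu)+h'(y,\mu),\qquad h\in V_j,\quad\deg_xh'<j .
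$$
Both terms depend polynomially on $(y,\mu)$, and at our point
\begin{equation}\label{close}
\dist(h(y,\mu),V_j^0)=O(\eps^{1/(2b_j)}).
\end{equation}

\medskip
\emph{Step 4. The reductions.} For each pair $(j,i_0)$ we define a reduction $P'$, which does not depend on $x$, $y$ or $\eps$. Let $\pi:V_j\to V_j^0$ be the orthogonal projection. The space $V_j^0$ has a basis consisting of forms of rank less than $\rho_j$. Applying Lemma \ref{schmidt} to this basis, we find at most $2D\rho_j\tau$ real forms $a_t$ with $1\le\deg a_t\le j/2$, and linear mappings $B_t$ from $V_j$ to forms of degree less than $j$, such that
$$
\pi(h)=\sum_ta_tB_t(h)\quad\hbox{for }h\in V_j .
$$
Introduce new auxiliary variables $\mu_i$, $i\ne i_0$, and $\zeta_t$. Let $P'$ be obtained from $P$ by replacing $P_{i_0}$ with
$$
h'(y,\mu)+\sum_t\zeta_tB_t(h(y,\mu)),
$$
and by adding the polynomials $a_t(x)-\zeta_t$ and the coordinates of $h(y,\mu)-\pi(h(y,\mu))$ in a basis of $V_j$. This is a reduction at the degree $j$, and its size is elementary in $\sigma$.

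At a zero of $P'$ we have $\mu\cdot P^{(j)}=0$ and $P_i=0$ for $i\ne i_0$, hence also $P_{i_0}=0$. So ${P'}^{-1}(0)$ projects into $P^{-1}(0)$. On the other hand, let $(x,y,\mu)$ be as in Step 3 and $\zeta_t=a_t(x)$. The point $(x,y,\mu,\zeta)$ lies in a fixed ball, and by \eqref{close},
$$
|P'(x,y,\mu,\zeta)|\le\eps^{1/b},\qquad\hbox{where }b=3b_3 .
$$
If $\eta$ is $b\sigma$-admissible for $P'$, then outside a negligible set we obtain
$$
\dist((x,y),P^{-1}(0))\le\eps^{1/(b\eta)} .
$$
Together with \eqref{case1}, this proves the proposition for a sufficiently large elementary function $E$.\hfill$\square$

\medskip
We now iterate. A single polynomial on $\rr^N$ is regarded as a system with $s=0$.

\begin{proposition}\label{upper}
Let $D\ge4$ and $k=k(\lfloor D/2\rfloor)$. There is $c=c(D)$ such that for all $p\ge1$ the number $A_k^{\circ c}(p)$ is $p$-admissible for every polynomial $f$ of degree at most $D$, in any number of variables. If $D=3\cdot2^{k-1}$, then the same is true for $A_k(cp)$.
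\end{proposition}

{\bf Proof.} Below, $c$ denotes various integers depending only on $D$. Consider \emph{chains} $P_0,P_1,\ldots,P_l$ of systems, where $P_0$ has size at most $\sigma_0=\sigma$, and $P_{i+1}$ is one of the reductions of $P_i$ given by Proposition \ref{step}, of size at most $\sigma_{i+1}=E(\sigma_i)$. Suppose that all chains starting at $P_0$ have at most $l$ steps. Then, by descending induction along the chains, the number
\begin{equation}\label{product}
\sigma_1\sigma_2\cdots\sigma_{l+1}\le\sigma_{l+1}^2\le E(E(\sigma_l))
\end{equation}
is $\sigma$-admissible for $P_0$.

For $i\ge2$ let $I_i$ be the set of integers $j$ with $3\cdot2^{i-2}\le j<3\cdot2^{i-1}$. Let $S_i(\sigma)$ be the supremum of $\sigma_l$ over all chains, starting from size at most $\sigma$, in which all reductions are at degrees less than $3\cdot2^{i-1}$. Thus $S_1(\sigma)=\sigma$.

Let $i\ge2$, and in such a chain consider the sum of those $x$-degrees of the components which belong to $I_i$. A reduction at a smaller degree does not change this sum. A reduction at $j\in I_i$ decreases it, because $j/2<3\cdot2^{i-2}$. Initially the sum is at most $D\sigma$. So there are at most $D\sigma$ reductions at degrees in $I_i$, and
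$$
S_i(\sigma)\le S_{i-1}\circ(E\circ S_{i-1})^{\circ D\sigma}(\sigma).
$$
If $S_{i-1}(\sigma)\le A_{i-1}(c\sigma)$, then $E\circ S_{i-1}\le A_{i-1}^{\circ c}$, and so $S_i(\sigma)\le A_i(c\sigma)$ by \eqref{ack}. By induction,
\begin{equation}\label{Sk}
S_k(\sigma)\le A_k(c\sigma).
\end{equation}

Now let $P_0=f$ and $\sigma=p+1$. We have $D<3\cdot2^k$, and the sum of the degrees belonging to $I_{k+1}$ is initially at most $D$. So every chain has at most $D$ reductions at degrees in $I_{k+1}$, and
$$
\sigma_l\le S_k\circ(E\circ S_k)^{\circ D}(p+1)\le A_k^{\circ c}(p).
$$
By \eqref{product}, this gives the first assertion.

Let $D=3\cdot2^{k-1}$, so that $k\ge2$. Let $h$ be the part of degree $D$ of $f$, and put $\rho=3c_0(p+1)$. If $\rk h\ge\rho$, then by Lemma \ref{key} with $W=\rr f$ and $q=3$, in any ball we have $|\nabla f|>\eps^{1/3}$ outside a set of volume $O(\eps^p)$. By Newton's method, $2$ is then $p$-admissible for $f$.

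If $\rk h<\rho$, write $h=\sum a_tb_t$ as in Lemma \ref{schmidt}. Let $P_0$ be the system consisting of $f-h+\sum y_tb_t$ and of the polynomials $a_t-y_t$. Its size is at most $cp$ and its $x$-degrees are less than $3\cdot2^{k-1}$. By \eqref{product}, \eqref{Sk} and \eqref{ack}, the number $A_k(cp)$ is $p$-admissible for $P_0$. The zeros of $P_0$ project to zeros of $f$, and $|P_0(x,y)|=|f(x)|$ for $y_t=a_t(x)$. So the same number is $p$-admissible for $f$.\hfill$\square$

\section{Examples}\label{secex}

Let $g(x,u)$ be a nonnegative polynomial on $\rr^\nu\times\rr$ which vanishes only at the origin. We say that $g$ has \emph{gain $\gamma$ and cost $v$} if for every $C$ there is $C'$ such that, for all small $\delta>0$ and all $|u|\le C\delta^{1/\gamma}$,
$$
\vol\{x:\ |x|\le C',\ g(x,u)\le C'\delta\}\ge\delta^v/C' .
$$
This property is preserved if we decrease $\gamma$ or increase $v$. The idea of the construction is that the variables of a polynomial which only has to be of size $\delta^{1/\gamma}$ cost $\gamma$ times less volume. So each gain pays for a much longer chain of equations at the next stage.

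Put $d_1=2$ and $d_k=3\cdot2^{k-2}$ for $k\ge2$.

\begin{proposition}\label{examples}
For all $k,m\ge1$ there is a polynomial mapping $F_{k,m}$ of degree at most $d_k$ such that $|F_{k,m}|^2$ has gain $2A_k(m)$ and cost $2m$.
\end{proposition}

{\bf Proof.} \emph{The case $k=1$.} Put $x_{m+1}=u$ and
$$
g=x_1^2+\sum_{i=1}^m(x_i-x_{i+1}^2)^2 .
$$
Given $u=O(\delta^{2^{-m-1}})$, choose $x_m,\ldots,x_1$ in turn with $|x_i-x_{i+1}^2|\le\sqrt\delta$. Then $x_i=O(\delta^{2^{-i}})$ and $g=O(\delta)$. So $g$ has gain $2^{m+1}$ and cost $m/2$.

\emph{Composition.} Let $g_i(x^{(i)},t_i)$, $i=1,\ldots,m$, have gains $\gamma_i\ge1$ and costs $v_i$, in disjoint groups of variables. Put $u=t_m$, $\Gamma_0=2$, $\Gamma_i=\Gamma_{i-1}\gamma_i$ and
\begin{equation}\label{comp}
g=t_0^2+\sum_{i=1}^m\bigl(t_{i-1}-g_i(x^{(i)},t_i)\bigr)^2 .
\end{equation}
If $g=0$, then $t_0=0$, so $g_1=0$, so $x^{(1)}=0$ and $t_1=0$, and so on. Thus $g$ vanishes only at the origin.

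Suppose that $t_i=O(\delta^{1/\Gamma_i})$. Then $g_i=O(\delta^{1/\Gamma_{i-1}})$ on a bounded set of points $x^{(i)}$ of volume at least a constant times $\delta^{v_i/\Gamma_{i-1}}$. Choose $t_{i-1}$ within $\sqrt\delta$ of $g_i$; then $t_{i-1}=O(\delta^{1/\Gamma_{i-1}})$. Doing this for $i=m,\ldots,1$, we get $t_0=O(\sqrt\delta)$ and $g=O(\delta)$. By Fubini's theorem,
\begin{equation}\label{cost}
g\hbox{ has gain }\Gamma_m\hbox{ and cost }\sum_{i=1}^m\Bigl(\frac12+\frac{v_i}{\Gamma_{i-1}}\Bigr).
\end{equation}

\emph{The case $k=2$.} Take the quartic from the case $k=1$, with $n$ in place of $m$. Add to it the sum of $(y_{ij}-x_ix_j)^2$ over all ordered pairs $i\ne j$ in $\{2,\ldots,n+1\}$, where the $y_{ij}$ are new variables. The resulting polynomial has gain $2^{n+1}$ and cost $n^2/2$. Its quartic part is the square of the quadratic form $x_2^2+\cdots+x_{n+1}^2$.

Put $a_i=A_2(i)$, and let $g_i$ be this polynomial for $n=2a_{i-1}$. Then $\gamma_i=2a_i^2$, $v_i=2a_{i-1}^2\le\Gamma_{i-1}$, and $g_i=c_i+q_i^2$ with $\deg c_i\le3$ and $\deg q_i=2$. In \eqref{comp} replace the $i$-th term of the sum by
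$$
(t_{i-1}-c_i-z_i^2)^2+(z_i-q_i)^2,
$$
with a new variable $z_i$. We obtain a sum of squares of cubics which vanishes only at the origin. Choosing $z_i$ within $\sqrt\delta$ of $q_i$ adds $1/2$ to each term of \eqref{cost}. So the cost is at most $2m$, and the gain is at least $2a_m$.

\emph{From $k\ge2$ to $k+1$.} Put $a_i=A_{k+1}(i)$ and $g_i=|F_{k,a_{i-1}}|^2$. Then $\gamma_i=2a_i$ and $v_i=2a_{i-1}\le\Gamma_{i-1}$. The polynomial \eqref{comp} is a sum of squares of polynomials of degree at most $2d_k=d_{k+1}$. By \eqref{cost}, it has gain $2a_m$ and cost $2m$.\hfill$\square$

\section{Proofs of Theorems \ref{main}, \ref{volume} and \ref{grad}}\label{secproofs}

{\bf Proof of Theorem \ref{main}.} We begin with the upper bounds. Put $D=2d$ and
$$
f(x,y)=|F(x)|^2+\sum_{j=1}^r(g_j(x)-y_j^2)^2 .
$$
We regard $f$ as a single polynomial on $\rr^{N+r}$. Its zero set projects onto $X$, which we may assume to be nonempty. Let $\eta$ be $(p+r+1)$-admissible for $f$. By Proposition \ref{upper} we can take for $\eta$ the right-hand side of \eqref{eqmain}, and that of \eqref{eqmain2} if $d=3\cdot2^{k-2}$.

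Let $x$ belong to the set in \eqref{measure}. For all $y$ such that $|y_j-\max\{0,g_j(x)\}^{1/2}|\le\eps$ for every $j$, we have $f(x,y)\le\eps$ and $\dist((x,y),f^{-1}(0))>\eps^{1/\eta}$. These points $y$ form a cube of volume $(2\eps)^r$, so \eqref{measure} follows by Fubini's theorem.

On the set $\{x\in B:\eps/2<\Phi(x)\le\eps\}$, the quotient $\dist(x,X)^\eta/\Phi(x)$ is $O(1/\eps)$ everywhere, and it is at most $2$ outside a set of volume $O(\eps^{p+1})$. Summing over $\eps=2^{-i}$, we see that it belongs to $L^p(B)$.

For the lower bound, put $m=\lfloor p/10\rfloor$, $A=A_k(m)$ and $F=F_{k,m}$. Then $\deg F\le d_k\le d$ and $F^{-1}(0)=\{0\}$. Use Proposition \ref{examples} with $\delta=\eps^2$ and $\eps^{1/A}\le u\le2\eps^{1/A}$. We obtain a subset of a fixed ball, of volume at least a constant times $\eps^{4m+1}$, on which $|F|=O(\eps)$ and the distance to the origin is at least $\eps^{1/A}$. If $\dist(\cdot,F^{-1}(0))^\eta/|F|\in L^p_{\rm loc}$, then $4m+1+p(\eta/A-1)\ge0$. Since $p\ge8m+2$, this gives $\eta\ge A/2$.\hfill$\square$

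\medskip
{\bf Proof of Theorem \ref{volume}.} Let $f$ have degree at most $D$, and let its zero set have codimension at least $n$ at the origin. In a small ball around the origin, the $\delta$-neighbourhood of this set has volume $O(\delta^n)$ (see \cite{W}). So, if $\eta$ is $p$-admissible for $f$, the set $\{|f|\le\eps\}$ has volume $O(\eps^p+\eps^{n/\eta})$ in this ball. Hence
$$
\lambda_0(f)\ge p\quad\hbox{whenever }n\ge p\eta .
$$
By Proposition \ref{upper} and \eqref{ack}, after increasing $c$ we may assume that $p\eta\le A_k^{\circ c}(p)$, and that $p\eta\le A_k(cp)$ if $D=3\cdot2^{k-1}$. In the first case take $p=\alpha_k^{\circ c}(n)-1$. In the second take $p=\lfloor(\alpha_k(n)-1)/c\rfloor$, and use $\lambda_0(f)\ge1/D$ if $p=0$. This gives the lower bounds.

For the upper bound, put $m=\alpha_k(n)$, $A=A_k(m)\ge n$ and
$$
f(x,u,w)=|F_{k,m}(x,u)|^2+(u-|w|^2)^2,\qquad w\in\rr^n .
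$$
This is a sum of squares of degree at most $2d_k\le D$, in more than $n$ variables, and it vanishes only at the origin. Choose $w$ with $|w|\le\delta^{1/(4A)}$, then $u$ within $\sqrt\delta$ of $|w|^2$, and then $x$ as in Proposition \ref{examples}. We find that $f=O(\delta)$ on a bounded set of volume at least a constant times $\delta^{1/4+1/2+2m}$. This set shrinks to the origin, so $\lambda_0(f)\le2m+1$.\hfill$\square$

\medskip
{\bf Proof of Theorem \ref{grad}.} We may assume that $f\ne0$ and $d\ge3$, and we put $D=d$. Consider tuples $G=(g_1,\ldots,g_t)$ of linearly independent forms of degrees between $1$ and $d$ such that $f=Q(G)$ for a polynomial $Q$. By homogeneity we can take $\deg Q\le d$. We start with the nonzero homogeneous parts of $f$. Put $L=d(3d-3)^{t-1}$, $q_d=2L$ and, for $j=d,\ldots,2$,
$$
\rho_j=c_0q_j(p+1+t),\qquad b_j=E_0(\rho_j),\qquad q_{j-1}=2b_j .
$$
Suppose that a nontrivial linear combination of the forms $g_i$ of some degree $j\ge2$ has rank less than $\rho_j$. By Lemma \ref{schmidt}, we can replace one of these forms by at most $4j\rho_j$ forms of smaller degrees. We then discard linearly dependent forms and recompute the above numbers for the new $t$.

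Under this operation the vector of the numbers of forms of degrees $d,\ldots,1$ decreases lexicographically, and it has only finitely many possible successors. By K\"onig's lemma, the process stops with $t$ bounded in terms of $d$ and $p$.

For the final $G$, apply Lemma \ref{key} to the span of the forms $g_i$ of degree at most $j$, for $j=d,\ldots,2$. Each time $V^0=0$. Let $x$ be a point of the unit ball outside the exceptional sets, whose volume is $O(\eps^{p+1})$. Suppose that $|\lambda\cdot dG(x)|\le\eps^{1/(2L)}$ for a unit vector $\lambda=(\lambda_1,\ldots,\lambda_d)$, split according to degrees. For $j=d,\ldots,2$ in turn, the lemma gives $|\lambda_j|=O(\eps^{1/b_j})$, so the terms of degree less than $j$ in $\lambda\cdot G$ have gradient at most $\eps^{1/q_{j-1}}$ at $x$. In the end $|\lambda_1|$ is close to $1$, while the corresponding linear form is small. This is impossible.

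So $|\lambda\cdot dG(x)|\ge\eps^{1/(2L)}|\lambda|$ for all $\lambda$. Take $\lambda=\nabla Q(G(x))$ and apply \eqref{DK} to $Q$. For $x$ near the origin with $\eps/2<|f(x)|\le\eps$, outside a set of volume $O(\eps^{p+1})$, we obtain
$$
|\nabla f(x)|\ge C^{-1}\eps^{1/(2L)}|f(x)|^{1-1/L}\ge C^{-1}|f(x)|^{1-1/(2L)} .
$$
On the exceptional set we have $|\nabla f|\ge C^{-1}|f|$, by \eqref{DK} applied to $f$, so the quotient $|f|^{1-1/(2L)}/|\nabla f|$ is $O(1/\eps)$ there. Summing over $\eps=2^{-i}$, we see that it is $p$-integrable near the origin. Since $L$ is bounded in terms of $d$ and $p$, this ends the proof.\hfill$\square$

\end{document}
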